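\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\title{On sums and differences along graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the exponent $11/6$ in the sums-differences theorem of Katz and Tao is not optimal. More precisely, there is an absolute constant $c>0$ such that if $A,B$ are finite subsets of an abelian group, $G\subseteq A\times B$, and each of $A$, $B$ and $A+_GB$ has at most $N$ elements, then
\[
|A-_GB|\leq N^{\frac{11}{6}-c}.
\]

It follows that the three-term arithmetic progressions in a set of $n$ integers have at most $n^{11/6-c}$ distinct common differences, which improves the upper bound in a problem of Erd\H{o}s.

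The proof uses entropy to describe a near-extremal configuration, and then shows that no such configuration exists.
\end{abstract}

\section*{Introduction}

Let $A$ and $B$ be finite subsets of an abelian group, and let $G\subseteq A\times B$. The \emph{sum set} and \emph{difference set along $G$} are
\[
A+_GB=\{a+b:(a,b)\in G\},\qquad A-_GB=\{a-b:(a,b)\in G\}.
\]
In his work on the Kakeya conjecture, Bourgain \cite{bourgain} discovered that if there are few sums along $G$, then the number of differences is smaller than the trivial bound by a power. This leads to the following problem.

\begin{problem}[Sums-differences]\label{prob}
Find the least exponent $\sigma$ such that for all $A$, $B$, $G$ and $N\geq 1$,
\[
|A|,\ |B|,\ |A+_GB|\leq N \quad\Longrightarrow\quad |A-_GB|\leq N^{\sigma}.
\]
\end{problem}

Trivially $\sigma\leq 2$, and Bourgain proved that $\sigma\leq 2-\frac1{13}$. The upper bound has stood at $11/6$ since the 1999 paper of Katz and Tao \cite{kt}. The lower bound below is due to Lemm \cite{lemm}, who developed a construction of Ruzsa; a very slight numerical refinement appears in \cite{ggtw}.

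\begin{theorem}[Katz, Tao]\label{thm:kt}
We have $\sigma\leq 11/6$.
\end{theorem}

\begin{theorem}[Lemm]\label{thm:lemm}
We have $\sigma\geq 1.77898$.
\end{theorem}

The same exponent governs two other questions.
\begin{itemize}
\item How many distinct common differences can the three-term arithmetic progressions in a set of $n$ integers have?
\item How large can the entropy of $X-Y$ be, given the entropies of $X$, $Y$ and $X+Y$, when the random variables $X$ and $Y$ are allowed to be dependent?
\end{itemize}
The first was asked by Erd\H{o}s, and its equivalence with Problem~\ref{prob} was noticed by Chan, see \cite{bloom}. For the second, see \cite{greenruzsa,lemm,taoslopes}.

Smaller exponents are available under stronger hypotheses. Katz and Tao obtained $7/4$ when $a+2b$ also takes at most $N$ values on $G$ \cite{kt}, and exponents approaching $1.675\ldots$ when more and more linear forms are controlled \cite{kt2}. Their arithmetic Kakeya conjecture predicts that the exponent can be brought arbitrarily close to $1$ in this way. These results give no information on $\sigma$ itself.

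\subsection*{Main results}

We settle the question of whether Theorem~\ref{thm:kt} is sharp.

\begin{theorem}\label{thm:main}
Let $c=10^{-100}$. Let $A,B$ be finite subsets of an abelian group, let $G\subseteq A\times B$, and suppose that $|A|,|B|,|A+_GB|\leq N$, where $N\geq1$. Then
\[
|A-_GB|\leq N^{\frac{11}{6}-c}.
\]
\end{theorem}

The content of the theorem is the strict inequality $\sigma<11/6$, and we have not tried to make $c$ large. The exact value of $\sigma$ remains unknown.

Our first corollary concerns the question of Erd\H{o}s.

\begin{corollary}\label{cor:ap}
Let $A\subseteq\mathbb R$ be finite. The number of $d$ for which $A$ contains a progression $x,\,x+d,\,x+2d$ is at most $|A|^{11/6-c}$.
\end{corollary}

To see this, take $B=A$, and let $G$ consist of the pairs whose midpoint lies in $A$. Then $|A+_GA|\leq|A|$, and $2d\in A-_GA$ for every such $d$.

Our second corollary is the entropy form of the theorem. Here $\HH$ denotes Shannon entropy.

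\begin{corollary}\label{cor:entropy}
Let $X,Y$ be random variables, not necessarily independent, taking finitely many values in an abelian group. Then
\[
\HH(X-Y)\leq\Big(\frac{11}{6}-c\Big)\max\{\HH(X),\HH(Y),\HH(X+Y)\}.
\]
\end{corollary}

The deduction is standard. Use natural logarithms, call the maximum $m$, fix $\eta>0$, and let $(\mathbf X,\mathbf Y)$ consist of $n$ independent copies of $(X,Y)$. By the law of large numbers there are sets $A,B,C$ of size at most $e^{n(m+\eta)}$ which contain $\mathbf X,\mathbf Y,\mathbf X+\mathbf Y$ respectively with probability $1-o(1)$. With $G=\{(a,b)\in A\times B:a+b\in C\}$ we have $n\HH(X-Y)\leq\log|A-_GB|+o(n)$. Now apply Theorem~\ref{thm:main}, and let $n\to\infty$ and then $\eta\to0$.

\subsection*{Techniques}

We suppose that Theorem~\ref{thm:kt} is almost attained, and reach a contradiction in four steps.
\begin{enumerate}
\item Katz and Tao count quadruples $(x,x',y,z)$ such that $(x,y)$, $(x',y)$, $(x,z-x)$ and $(x',z-x')$ all lie in $G$. Near-equality in their count says that certain linear forms in a random quadruple are almost independent.
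\item We bound the entropy of $x$, given $x-x'$, from above and from below. The two bounds meet exactly at the exponent $11/6$, and this forces further independence, see Proposition~\ref{prop:structure}.
\item We resample the quadruple with $x-x'$ and $x+y$ held fixed, which moves $(x,y)$ by some $(\Delta,-\Delta)$. The shift $\Delta$ turns out to be almost determined by the old and new values of $x+x'-z$.
\item The old and new values of $x-y$ are the ends of a three-term progression with common difference $\Delta$. After a suitable conditioning, two consecutive terms are almost independent of $\Delta$, while the remaining term is far from independent of it. Lemma~\ref{lem:sign} shows that this is impossible.
\end{enumerate}

The first step is the argument of \cite{kt}, written in terms of entropy. In this language the Cauchy--Schwarz inequality is replaced by taking conditionally independent copies, a device used by Zhang and Yeung \cite{zy} for information inequalities and by Tao \cite{taoentropy} for sum sets. Lemma~\ref{lem:sign}, which is needed in both the third and the fourth step, combines two known ideas. One is the sum-difference inequality for entropy \cite{taoentropy}, which we have to run for dependent variables. The other is the pigeonholing over iterated sums that underlies the asymmetric Balog--Szemer\'edi--Gowers theorem; this goes back to Bourgain, see \cite[Section 2.6]{taovu}.

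The third step is the one to improve if a reasonable value of $c$ is wanted. There we pigeonhole over about $300$ scales, and the error doubles at each of them. The other steps together lose a factor of only a few thousand.

\section{Preliminaries}

All random variables take finitely many values. We write $\HH(P\mid S)$ for conditional entropy, and
\[
\II(P;Q\mid S)=\HH(P\mid S)-\HH(P\mid Q,S)
\]
for conditional mutual information. We say that $P$ \emph{determines} $Q$ if $Q$ is a function of $P$. Nothing in this section depends on the base of the logarithm.

\subsection{Entropy inequalities}

We use without comment that mutual information is symmetric and non-negative, that it does not increase when an argument is replaced by something which that argument determines, and that it obeys the chain rule $\II(P;Q,S)=\II(P;S)+\II(P;Q\mid S)$. In particular
\begin{equation}\label{e:basic}
\II(P;Q\mid S)\leq \II(P;Q,S)\leq \II(P;S)+\HH(Q\mid S).
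\end{equation}
Since $\HH(S)=\HH(S\mid P)+\II(P;S)$, it follows that
\begin{equation}\label{e:common}
\HH(S)\leq \HH(S\mid P)+\HH(S\mid Q)+\II(P;Q).
\end{equation}
These inequalities remain true when every term is conditioned on a further variable. We need submodularity in the following form: if each of $P$ and $Q$ determines $S$, and $(P,Q)$ determines $T$, then
\begin{equation}\label{e:submod}
\HH(S)+\HH(T)\leq \HH(P)+\HH(Q).
\end{equation}

A \emph{copy of $P$ over $S$} is a random variable $P'$ such that $(P',S)$ has the same distribution as $(P,S)$, and $P,P'$ are conditionally independent given $S$. One always exists on an extension of the probability space, and
\begin{equation}\label{e:copy}
\HH(P,P',S)=2\HH(P,S)-\HH(S).
\end{equation}

\subsection{Reversing a sign}

The next lemma says that if $Y$ and $Y+X$ are both nearly independent of $X$, then so is $Y-X$. The entropy of $X$ is allowed to be much smaller than that of $Y$.

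\begin{lemma}\label{lem:sign}
Let $X,Y$ take values in an abelian group, let $W$ be any random variable, and let $k\geq1$ be an integer. Then
\[
(k+1)\,\II(X;Y-X\mid W)\leq \HH(Y\mid W)+5\cdot2^k\big(\II(X;Y\mid W)+\II(X;Y+X\mid W)\big).
\]
\end{lemma}

\begin{proof}
Both sides are averages over the values of $W$, so we may assume that $W$ is constant. Put $h=\HH(Y)$ and $\gamma=\II(X;Y)+\II(X;Y+X)$.

Let $P_0,P_1,P_2,\dots$ be the Markov chain in which $(P_{i-1},P_i)$ is distributed as $(Y,Y+X)$ for odd $i$, and as $(Y+X,Y)$ for even $i$. Its steps $\xi_i=P_i-P_{i-1}$ satisfy $\II(\xi_i;P_{i-1})\leq\gamma$. By subadditivity and the Markov property, for all $j,n\geq0$,
\begin{equation}\label{e:walk}
\II(P_j;\xi_{j+1},\dots,\xi_{j+n})\leq\sum_{i=j+1}^{j+n}\big(\HH(\xi_i)-\HH(\xi_i\mid P_{i-1})\big)\leq n\gamma .
\end{equation}

Write $e_n=\HH(P_n-P_0)$, and fix $n\geq1$. Run from $P_n$, the chain has the same law forwards as backwards, so $\HH(P_{2n}-P_n)=e_n$ too. By \eqref{e:walk}, both $\HH(P_n\mid P_0)$ and $\HH(P_{2n}\mid P_n)$ are at least $e_n-n\gamma$. Hence
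\[
\HH(P_0,P_n,P_{2n})\geq h+2e_n-2n\gamma .
\]
The variable $L=P_0-P_n+P_{2n}$ is determined by each of the pairs $(P_0,P_{2n}-P_n)$ and $(P_{2n},P_n-P_0)$. Each pair has entropy at most $h+e_n$, and together they determine $(P_0,P_n,P_{2n})$. So \eqref{e:submod} gives $\HH(L)\leq h+2n\gamma$.

Next we use the identity
\[
2P_0-P_n=L-(P_{2n}-P_0).
\]
This variable is determined by each of $(P_0,P_n)$ and $(L,P_{2n}-P_0)$, and again the two pairs together determine $(P_0,P_n,P_{2n})$. By \eqref{e:submod} and the Markov property,
\[
\HH(2P_0-P_n)\leq \HH(L)+e_{2n}-\HH(P_{2n}\mid P_n)\leq h+e_{2n}-e_n+3n\gamma .
\]
On the other hand, $2P_0-P_n=(P_0-\xi_1)-\xi_2-\dots-\xi_n$, where $P_0-\xi_1$ is distributed as $Y-X$. The Markov property and \eqref{e:walk} give $\II(P_0,P_1;\xi_2,\dots,\xi_n)\leq(n-1)\gamma$, and therefore
\[
\HH(2P_0-P_n)\geq \HH(P_0-\xi_1\mid\xi_2,\dots,\xi_n)\geq \HH(Y-X)-(n-1)\gamma .
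\]
As $\HH(Y-X\mid X)=\HH(Y\mid X)\geq h-\gamma$, the last two displays imply that
\[
\II(X;Y-X)\leq e_{2n}-e_n+4n\gamma .
\]

Summing over $n=1,2,4,\dots,2^{k-1}$, we find that $k\,\II(X;Y-X)\leq e_{2^k}-e_1+4\cdot2^k\gamma$. Finally $e_1=\HH(X)\geq\II(X;Y-X)$, while \eqref{e:walk} gives $e_{2^k}\leq\HH(P_{2^k}\mid P_0)+2^k\gamma\leq h+2^k\gamma$.
\end{proof}

\section{Auxiliary entropy bounds}\label{sec:aux}

From now on $A,B,G,N$ are as in Theorem~\ref{thm:main}, and $C=A+_GB$. We may assume that $N>1$ and that $G$ is non-empty. By keeping one pair for each difference, we may also assume that $|G|=|A-_GB|$. Thus
\begin{equation}\label{e:inj}
\text{if $(P,Q)$ takes values in $G$, then $P-Q$ determines $(P,Q)$.}
\end{equation}
\emph{All logarithms are now taken to the base $N^{1/6}$.} A random variable with values in $A$, in $B$ or in $C$ then has entropy at most $6$, and Theorem~\ref{thm:kt} reads $\log|G|\leq11$.

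We first consider two edges of $G$ with a common vertex.

\begin{lemma}\label{lem:fork}
Suppose that $(P,Q_1)$ and $(P,Q_2)$ take values in $G$, and let $F=\HH(P,Q_1,Q_2)$. Then
\begin{align}
\HH(Q_1-Q_2)&\leq 24-F,\label{e:fork1}\\
\HH(Q_1-Q_2)&\geq 2F-24,\label{e:fork2}\\
\HH(P+Q_1+Q_2)&\geq 2F-24.\label{e:fork3}
\end{align}
The same bounds hold if instead $(Q_1,P)$ and $(Q_2,P)$ take values in $G$.
\end{lemma}

\begin{proof}
Our assumptions are symmetric in $A$ and $B$, so it is enough to treat the first case. Inequality \eqref{e:fork1} is \eqref{e:submod} for the pairs $(Q_1,Q_2)\in B^2$ and $(P+Q_1,P+Q_2)\in C^2$.

For \eqref{e:fork2}, let $S=P+Q_1$, and let $P'$ be a copy of $P$ over $(S,Q_2)\in C\times B$. Then $(P',S-P')$ and $(P',Q_2)$ lie in $G$, and $\HH(P,P',S,Q_2)\geq2F-12$ by \eqref{e:copy}. We have
\[
P'-Q_2=P-(S-P')+(Q_1-Q_2).
\]
By \eqref{e:inj}, the three variables $P\in A$, $S-P'\in B$ and $Q_1-Q_2$ determine $(P',Q_2)$, and hence all of $(P,P',S,Q_2)$. So $2F-12\leq12+\HH(Q_1-Q_2)$.

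For \eqref{e:fork3}, let $P'$ instead be a copy of $P$ over $(Q_1,Q_2)$. Then $(P',Q_1)$ and $(P',Q_2)$ lie in $G$, and $\HH(P,P',Q_1,Q_2)\geq2F-12$. This time
\[
P'-Q_2=P+(P'+Q_1)-(P+Q_1+Q_2),
\]
so $P\in A$, $P'+Q_1\in C$ and $P+Q_1+Q_2$ determine $(P,P',Q_1,Q_2)$. We conclude as before.
\end{proof}

Inequalities \eqref{e:fork1} and \eqref{e:fork2} give $F\leq16$, and one can arrange that $F\geq2\log|G|-6$. This is Katz and Tao's proof of Theorem~\ref{thm:kt}. We now examine the case of near-equality, so suppose that
\begin{equation}\label{e:near}
\log|G|\geq11-\eps
\end{equation}
for some $\eps\geq0$.

Let $(X,Y)$ be uniformly distributed on $G$. Take a copy $Y^*$ of $Y$ over $X$, put $Z=X+Y^*$, and let $X'$ be a copy of $X$ over $(Y,Z)$. We write
\[
\Omega=(X,X',Y,Z).
\]
The distribution of $\Omega$ is unchanged when $X$ and $X'$ are exchanged, and the four pairs
\[
(X,Y),\qquad (X',Y),\qquad (X,Z-X),\qquad (X',Z-X')
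\]
take values in $G$. Two applications of \eqref{e:copy} give
\begin{equation}\label{e:large}
\HH(X,Y,Z)=\HH(X',Y,Z)\geq16-2\eps,\qquad \HH(\Omega)\geq20-4\eps .
\end{equation}
We shall work with the linear forms
\[
R=X-X',\qquad K=X+Y,\qquad V=Z-X',\qquad U=X-V,\qquad T=V-Y.
\]
Note that $U=X+X'-Z$ is symmetric in $X$ and $X'$. Since $U+T=X-Y$ and $U+R=X-(Z-X)$, we see from \eqref{e:inj} that
\begin{equation}\label{e:det}
(U,T)\text{ determines }(X,Y),\qquad (U,R)\text{ determines }(X,X',Z).
\end{equation}

\begin{proposition}\label{prop:structure}
Assume \eqref{e:near}. Then
\begin{align}
\HH(T)&\leq8+2\eps, & \II(T;U)&\leq6\eps,\label{e:s1}\\
\II(X;X'\mid U)&\leq6\eps, & \II(Y;R\mid U)&\leq12\eps,\label{e:s2}\\
\II(U;K\mid R)&\leq12\eps, & \II(U;R,K)&\leq24\eps,\label{e:s3}\\
\II(V;X,K\mid R)&\leq12\eps. & &\label{e:s4}
\end{align}
\end{proposition}

\begin{proof}
The bound on $\HH(T)$ is \eqref{e:fork1} for the edges $(X',V)$ and $(X',Y)$, together with \eqref{e:large}. By \eqref{e:det}, the triple $(T,U,X')$ determines $\Omega$. Also $\HH(U,X')\leq12$, because $X'-U=Z-X\in B$. Hence
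\[
\II(T;U)+\II(T;X'\mid U)=\HH(T)+\HH(U,X')-\HH(\Omega)\leq6\eps .
\]
This proves \eqref{e:s1}. Using \eqref{e:det} again, it also gives $\II(X,Y;X'\mid U)\leq6\eps$, and by symmetry $\II(X',Y;X\mid U)\leq6\eps$. Both parts of \eqref{e:s2} follow, the second because
\[
\II(Y;R\mid U)\leq\II(Y;X,X'\mid U)=\II(Y;X\mid U)+\II(Y;X'\mid U,X)\leq12\eps .
\]

For the remaining claims we estimate $\HH(X\mid R)$ in two ways. Applying \eqref{e:fork2} to the edges $(X,Y)$ and $(X',Y)$, we have
\begin{equation}\label{e:R1}
\HH(R)\geq2\HH(X,X',Y)-24 .
\end{equation}
Each of the pairs $(X,Z-X')$ and $(X',Z-X)$ lies in $A\times B$ and determines $U$, so $\HH(U)\leq24-\HH(X,X',Z)$ by \eqref{e:submod}. By \eqref{e:det} we have $\HH(X,X',Z)=\HH(U)+\HH(R)-\II(U;R)$, and therefore
\begin{equation}\label{e:R2}
\HH(R)\geq2\HH(X,X',Z)-24+\II(U;R).
\end{equation}
We average \eqref{e:R1} and \eqref{e:R2}, and substitute the identity
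\[
\HH(X,X',Y)+\HH(X,X',Z)=\HH(\Omega)+\HH(R)+\HH(X\mid R)+\II(Y;Z\mid X,X').
\]
Since $\II(Y;Z\mid X,X')=\II(K;V\mid R,X)$, the result is
\begin{equation}\label{e:above}
\HH(X\mid R)+\II(K;V\mid R,X)+\tfrac12\II(U;R)\leq24-\HH(\Omega)\leq4+4\eps .
\end{equation}

In the other direction, let $S=Y+Z$. Applying \eqref{e:fork3} to the edges $(X,Z-X)$ and $(X,Y)$, we get $\HH(S)\geq8-4\eps$. As $Z-X\in B$ and $S-(Z-X)=X+Y\in C$, we have $\HH(S,Z-X)\leq12$, and likewise $\HH(S,Z-X')\leq12$. These two pairs together determine $(R,V,K)$, so \eqref{e:submod} gives $\HH(R,V,K)\leq16+4\eps$. Since $(X,R,V,K)$ determines $\Omega$,
\begin{equation}\label{e:below}
\HH(X\mid R,V,K)\geq4-8\eps .
\end{equation}

Subtracting \eqref{e:below} from \eqref{e:above} yields
\begin{equation}\label{e:slack}
\II(X;V,K\mid R)+\II(K;V\mid R,X)+\tfrac12\II(U;R)\leq12\eps .
\end{equation}
By the chain rule, each of $\II(V;X,K\mid R)$ and $\II(K;X,V\mid R)$ is at most the sum of the first two terms of \eqref{e:slack}. The former gives \eqref{e:s4}. As $U=X-V$, the latter gives $\II(U;K\mid R)+\frac12\II(U;R)\leq12\eps$, which implies both parts of \eqref{e:s3}.
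\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We keep the notation of Section~\ref{sec:aux}, and set $\eps=2^{-310}$. Since $\eps/6>10^{-100}$, it suffices to show that \eqref{e:near} is false. Suppose that it holds.

Let $\Omega_0=(X_0,X_0',Y_0,Z_0)$ be a copy of $\Omega$ over $(R,K)$, and let $U_0=X_0+X_0'-Z_0$. We have $X_0-X_0'=R$ and $X_0+Y_0=K$, so we can define
\[
\Delta=X-X_0=X'-X_0'=Y_0-Y.
\]
By \eqref{e:det}, the pair $(U,R)$ determines $X$, and $(U_0,R)$ determines $X_0$. The joint distribution of $(\Omega,\Omega_0)$ is symmetric, and conditional independence turns \eqref{e:s3} into
\begin{equation}\label{e:fresh}
\II(U;\Omega_0)=\II(U_0;\Omega)\leq24\eps,\qquad \II(U_0;\Omega\mid R)\leq12\eps .
\end{equation}

We first show that
\[
\delta:=\HH(\Delta\mid U,U_0)
\]
is small. We then prove two incompatible bounds for $\II(\Delta;D\mid W)$, where
\[
D=X-Y,\qquad W=(U_0,\ \Delta-U).
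\]

\subsection{Proof of Theorem~\ref{thm:main} -- The shift}

Let $W_1=(U,U_0,X_0)$. Given $U$, the pair $(R,U_0)$ determines $X$ and $X_0$. Hence, by \eqref{e:basic}, \eqref{e:s2} and \eqref{e:fresh},
\[
\II(X;Y\mid W_1)\leq\II(Y;R,U_0\mid U)=\II(Y;R\mid U)+\II(Y;U_0\mid U,R)\leq24\eps .
\]
Since $Y+X=Y_0+X_0$, the same estimate with $\Omega$ and $\Omega_0$ exchanged gives
\[
\II(X;Y+X\mid W_1)=\II(X;Y_0\mid W_1)\leq\II(Y_0;R,U\mid U_0)\leq24\eps .
\]
However, $Y-X$ determines $X$ by \eqref{e:inj}, and so $\II(X;Y-X\mid W_1)=\HH(X\mid W_1)=\HH(\Delta\mid W_1)$. Lemma~\ref{lem:sign} with $k=299$ now shows that
\begin{equation}\label{e:shift}
\HH(\Delta\mid U,U_0,X_0)\leq\frac{6+240\cdot2^{299}\eps}{300}\leq\frac1{50}+2^{299}\eps .
\end{equation}

Exchanging $X$ with $X'$, and at the same time $X_0$ with $X_0'$, replaces $(R,K)$ by the equivalent pair $(-R,K-R)$. This exchange therefore preserves the joint distribution of $(\Omega,\Omega_0)$, and it fixes $U$, $U_0$ and $\Delta$. So \eqref{e:shift} also holds with $X_0'$ in place of $X_0$. Furthermore, by \eqref{e:s2} and \eqref{e:fresh},
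\[
\II(X_0;X_0'\mid U,U_0)\leq\II(X_0;X_0'\mid U_0)+\II(X_0;U\mid U_0,X_0')\leq30\eps .
\]
Applying \eqref{e:common} conditionally on $(U,U_0)$, we conclude that
\begin{equation}\label{e:delta}
\delta\leq\frac1{25}+2^{300}\eps+30\eps<0.041 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main} -- Upper bound}

Put $D_0=X_0-Y_0$ and $M=D_0+\Delta$. Then
\[
D=M+\Delta,\qquad T=D-U=M+(\Delta-U).
\]
In particular $M$ and $T$ determine one another once $W$ is known, so $\HH(M\mid W)\leq8+2\eps$ by \eqref{e:s1}.

The variables $(W,\Delta)$ and $(U,U_0,\Delta)$ determine one another. Using \eqref{e:basic} and \eqref{e:fresh}, we have
\[
\II(\Delta;D_0\mid W)\leq\II(D_0;U,\Delta\mid U_0)\leq\II(D_0;U\mid U_0)+\delta\leq24\eps+\delta .
\]
Similarly, with the help of \eqref{e:s1},
\[
\II(\Delta;M\mid W)=\II(\Delta;T\mid W)\leq\II(T;U,U_0,\Delta)\leq\II(T;U)+\II(T;U_0\mid U)+\delta\leq30\eps+\delta .
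\]
We apply Lemma~\ref{lem:sign} with $k=3$, and with $-\Delta$ and $M$ in the roles of $X$ and $Y$. The variables $Y+X$ and $Y-X$ of the lemma are then $D_0$ and $D$, and we obtain
\begin{equation}\label{e:upper}
4\,\II(\Delta;D\mid W)\leq8+2\eps+40(54\eps+2\delta)=8+2162\eps+80\delta .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main} -- Lower bound}

We claim that $W$ carries little information about $D$. Since $D=2X-K$,
\[
\II(D;W)\leq\II(R;W)+\II(X,K;W\mid R).
\]
For the first term, \eqref{e:basic}, \eqref{e:s3} and \eqref{e:fresh} give
\[
\II(R;W)\leq\II(R;U,U_0,\Delta)\leq\II(R;U)+\II(R;U_0\mid U)+\delta\leq48\eps+\delta .
\]
For the second, observe that $\Delta-U=V-X_0$, and recall that $(U_0,R)$ determines $X_0$. So, given $R$, the pair $(V,U_0)$ determines $W$. By \eqref{e:s4} and \eqref{e:fresh},
\[
\II(X,K;W\mid R)\leq\II(X,K;V\mid R)+\II(X,K;U_0\mid R,V)\leq24\eps .
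\]

We have $\HH(D)=\log|G|\geq11-\eps$ by \eqref{e:inj}, and so $\HH(D\mid W)\geq11-73\eps-\delta$. On the other hand, $(W,\Delta)$ determines $U$ and $D=U+T$, which shows that $\HH(D\mid W,\Delta)\leq\HH(T)\leq8+2\eps$. Therefore
\begin{equation}\label{e:lower}
\II(\Delta;D\mid W)\geq3-75\eps-\delta .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main} -- Conclusion}

Together, \eqref{e:upper} and \eqref{e:lower} give
\[
4\leq2462\eps+84\delta .
\]
By \eqref{e:delta} the right-hand side is less than $3.5$, a contradiction. Hence $\log|G|<11-\eps$, that is,
\[
|A-_GB|=|G|<N^{\frac{11}{6}-\frac{\eps}{6}}\leq N^{\frac{11}{6}-c}.
\]
This proves Theorem~\ref{thm:main}. \qed

\end{document}
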